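\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\title{On thetas and maximum independent sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that the Max Weight Independent Set problem can be solved in
  quasi-polynomial time in theta-free graphs. This class contains all
  claw-free graphs, all even-hole-free graphs and the original layered
  wheels, and its treewidth is not bounded by any function of the clique
  number and the logarithm of the number of vertices. The algorithm comes
  from a structure theorem: every theta-free graph has a set of vertices
  with polylogarithmic independence number whose deletion leaves an extended
  strip decomposition in which no particle contains more than half of the
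  vertices. We also prove that any two non-adjacent vertices of a theta-free
  graph are separated by a set with polylogarithmic independence number.
\end{abstract}

\section{Introduction}

All graphs are finite and simple, and $\log$ is the logarithm in base~2. We
identify an induced subgraph with its vertex set, and \emph{path} always
means induced path. The clique number of $G$ is $\omega(G)$. For
$X\subseteq V(G)$, we write $\alpha(X)$ for the largest size of an
independent subset of $X$, $N(X)$ for the set of vertices outside $X$ with a
neighbor in $X$, and $N[X]$ for $X\cup N(X)$. Two disjoint sets are
\emph{complete} if all edges between them are present, and
\emph{anticomplete} if none is. A set $X$ \emph{separates} $u$ from $v$ if
$u$ and $v$ lie in different components of $G\setminus X$.

A \emph{theta} is a graph formed by three paths of length at least~2 with the
same two ends and with pairwise anticomplete interiors. A graph is
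\emph{theta-free} if no induced subgraph of it is a theta. The Max Weight
Independent Set problem (MWIS) asks for an independent set of largest weight
in a graph with non-negative weights on the vertices. A running time is
\emph{quasi-polynomial} if it is $2^{(\log n)^{O(1)}}$ on $n$-vertex graphs.

Our main result is a quasi-polynomial algorithm for MWIS in theta-free graphs.
This is the class in which Sintiari and Trotignon~\cite{ST} built their first
\emph{layered wheels}, which are triangle-free and have arbitrarily large
treewidth. Chudnovsky and Trotignon~\cite{CT} later used layered wheels to
show that treewidth bounded in terms of the clique number does not imply
bounded tree-independence number, contrary to a conjecture of Dallard,
Milani\v c and \v Storgel~\cite{DMS}. They observed that their graphs have
logarithmic treewidth, and suggested that this could be the basis of an
algorithm for MWIS. We show that in theta-free graphs, a set of
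polylogarithmic independence number does account for everything that maximum
matching cannot handle.

\subsection*{Conjectures and questions}

Thetas are one of the four kinds of Truemper configurations, along with
prisms, pyramids and wheels. Excluding the other three leaves MWIS NP-hard,
so the problem is the following. As far as we know it was open; see~\cite{RTV}
for background.

\begin{question}\label{q:main}
  Is MWIS NP-hard in theta-free graphs?
\end{question}

The answer is no, unless every problem in NP can be solved in
quasi-polynomial time; see Theorem~\ref{th:algo} below.

Two families of subclasses were understood before. The first is solved by
matching techniques. It includes claw-free graphs~\cite{Minty,NT} and (theta,
wheel)-free graphs~\cite{RTV}, where MWIS is polynomial. The second is solved
by tree decompositions. Graphs with no three-path-configuration have
logarithmic treewidth when the clique number is bounded~\cite{ACHS}, and
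polylogarithmic tree-independence number in general~\cite{CHLS}.
Even-hole-free graphs also have polylogarithmic tree-independence
number~\cite{CGHLS}. These last two results give quasi-polynomial algorithms,
and both classes are covered by Theorem~\ref{th:algo}.

Tree decompositions alone cannot answer Question~\ref{q:main}, because line
graphs of cubic expanders are theta-free, have clique number~3 and have linear
treewidth. Line graphs also contain every graph as an induced minor, so the
recent approximation schemes for classes excluding an induced
minor~\cite{BC,CMPRR} do not apply. Nor does the quasi-polynomial algorithm
for graphs with no long claw~\cite{GLMPPR}, since every forest is theta-free.

The algorithms of~\cite{CHLS,CGHLS} depend on separating pairs of vertices,
which leads to a second question.

\begin{question}\label{q:pair}
  Are any two non-adjacent vertices of an $n$-vertex theta-free graph
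  separated by a set $X$ with $\alpha(X)\le(\log n)^{O(1)}$?
\end{question}

The answer is yes; see Theorem~\ref{th:pair} below. A constant bound is
impossible: in the triangle-free layered wheels of~\cite{ST}, two non-adjacent
vertices of one layer are joined through each of the later layers.

\subsection*{Unanswered questions}

Our algorithm is not polynomial, and we have not tried to optimize the
exponent of the logarithm.

\begin{question}
  Is MWIS solvable in polynomial time in theta-free graphs?
\end{question}

We use in several places that $K_{2,3}$ is a theta. Hence our proof does not
settle the following, which would also extend~\cite{GLMPPR}.

\begin{question}
  For fixed $t$, is MWIS solvable in quasi-polynomial time in graphs with no
  induced theta whose three paths have length at least $t$?
\end{question}

\subsection*{Tools to find separators}

Since $K_{2,3}$ is a theta, the common neighbors of two non-adjacent vertices
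of a theta-free graph form a set with independence number at most~2. We use
this without further comment. We also need the two results below, and two more
that are stated in Section~\ref{sec:def}.

\begin{lemma}[Gy\'arf\'as path argument, see~\cite{CPPT,MMNOPRS}]\label{l:gy}
  Given an $n$-vertex graph $G$, one can find in polynomial time a possibly
  empty path $Q$ such that every component of $G\setminus N[Q]$ has at most
  $n/2$ vertices.
\end{lemma}

\begin{theorem}[Chudnovsky, E~S and Lokshtanov, see~\cite{CEL}]\label{th:cel}
  For every positive integer $c$ there is an integer $d$ with the following
  property. Let $\mathcal C$ be a hereditary class such that in every
  $G\in\mathcal C$, any two non-adjacent vertices are separated by a set of
  size at most $(\omega(G)\log|V(G)|)^c$. Then in every $G\in\mathcal C$, any
  two non-adjacent vertices are separated by a set $X$ with
  $\alpha(X)\le\log^d|V(G)|$.
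\end{theorem}

Parts of our plan come from earlier work. Combining a Gy\'arf\'as path with
the three-in-a-tree theorem is an idea of~\cite{CPPT}, and shortening the path
repeatedly is an idea of~\cite{MMNOPRS}. Passing from dominated separators to
separators of small independence number, by separating the dominating vertices
from one another, follows~\cite{CHLS,CGHLS,CCLMS}. Lemma~\ref{l:find} is a
simple case of the container method of~\cite{CEL}. The main new step is to
turn three neighborhoods into cliques before applying the three-in-a-tree
theorem. This lets us use terminals of large degree, such as the hubs of a
layered wheel, without deleting their neighbors.

\subsection*{Outline of the paper}

Section~\ref{sec:def} recalls strip decompositions. Section~\ref{sec:tripod}
describes the graphs in which three given sets cannot be joined by a tripod.
This description is used in Section~\ref{sec:pair} to separate two vertices,
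and in Section~\ref{sec:bal} to find a balanced strip decomposition after
deleting a few neighborhoods. Section~\ref{sec:app} combines the two results
and gives the algorithm.

\section{Definition of strip decompositions}\label{sec:def}

We abbreviate ``extended strip decomposition'' to \emph{strip decomposition}.
A strip decomposition of a graph $G$ consists of a graph $H$ with no isolated
vertex and of the following subsets of $V(G)$, any of which may be empty.
There is an \emph{atom} $\eta(x)$, $\eta(xy)$ or $\eta(xyz)$ for each vertex
$x$, edge $xy$ and triangle $xyz$ of $H$. Each edge $xy$ also has two
\emph{ends} $\eta(xy,x),\eta(xy,y)\subseteq\eta(xy)$, which may intersect.
Three rules must hold.
\begin{enumerate}
\item Each vertex of $G$ is in exactly one atom.
\item\label{r:join} If $xy$ and $xz$ are distinct edges of $H$, then
  $\eta(xy,x)$ is complete to $\eta(xz,x)$.
\item\label{r:edges} Each edge of $G$ between two different atoms is given by
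  rule~\ref{r:join}, or joins some $\eta(x)$ to an end $\eta(xy,x)$, or joins
  some $\eta(xyz)$ to $\eta(xy,x)\cap\eta(xy,y)$ for an edge $xy$ of that
  triangle.
\end{enumerate}

For $x\in V(H)$, let $\pi(x)$ be the union of the ends $\eta(xy,x)$ at $x$.
The \emph{particle} of an edge $xy$ is
\[
  A(xy)=\eta(xy)\cup\eta(x)\cup\eta(y)\cup\bigcup_{z}\eta(xyz),
\]
where the last union is over the triangles containing $xy$. Every vertex of
$G$ is in a particle, and rule~\ref{r:edges} gives
\begin{equation}\label{eq:bd}
  N(A(xy))\subseteq(\pi(x)\cup\pi(y))\setminus\eta(xy).
\end{equation}
A vertex $z$ of $G$ is \emph{peripheral} if $\pi(x)=\{z\}$ for some vertex $x$
of degree~1 in $H$.

A strip decomposition restricts to any induced subgraph. Decompositions of the
components of a graph combine into a decomposition of the graph. Any graph can
be taken as the atom of a single edge.

\begin{theorem}[Chudnovsky and Seymour, see~\cite{CS}]\label{th:tree}
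  Given a graph and three pairwise non-adjacent vertices of it, one can find in
  polynomial time either an induced tree containing all three, or a strip
  decomposition in which all three are peripheral.
\end{theorem}

This is proved in~\cite{CS} for connected graphs. The general case follows,
since a component with at most two of the three vertices can be taken as the
atom of a single edge. An isolated vertex of $H$ can always be given a pendant
edge with empty sets.

\begin{theorem}[Chudnovsky, Pilipczuk, Pilipczuk and Thomass\'e,
  see~\cite{CPPT}]\label{th:match}
  Given a weighted graph and a strip decomposition of it, one can solve MWIS in
  polynomial time with polynomially many calls to an oracle for MWIS, each on
  an induced subgraph contained in a particle.
\end{theorem}

The next two lemmas are essentially in~\cite{CPPT,MMNOPRS}. We prove them in
the form that we need.

\begin{lemma}\label{l:tidy}
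  In Theorem~\ref{th:tree}, the decomposition can be chosen so that for every
  particle $A$ there is a set $W$ of at most two vertices with
  $N(A)\subseteq N[W]$.
\end{lemma}

\begin{proof}
  Suppose that $x$ has degree at least~2 in $H$ and $\eta(xy,x)=\emptyset$.
  Detach the edge $xy$ from $x$ and attach it to a new vertex instead. For each
  triangle $xyz$, all neighbors of $\eta(xyz)$ are in $\pi(z)$, so we may move
  this atom into $\eta(z)$. Peripheral vertices remain peripheral. After
  repeating this, every end at a vertex of degree at least~2 is non-empty. For
  an edge $xy$, let $W$ have one vertex from each non-empty end of $xy$. Then
  rule~\ref{r:join} and~\eqref{eq:bd} give $N(A(xy))\subseteq N[W]$.
\end{proof}

\begin{lemma}\label{l:legs}
  Let $L_1,L_2,L_3$ be pairwise anticomplete paths, each starting at a
  peripheral vertex. Then every particle is anticomplete to one of them.
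\end{lemma}

\begin{proof}
  Suppose that $L_i$ meets the atom of an edge $f$. We claim that $f$ has an
  endpoint $w$ such that $L_i$ is the only one of the three paths that meets
  $\pi(w)$. Let $p$ be the first vertex of $L_i$ in $\eta(f)$. If $p$ is the
  first vertex of $L_i$, then $\pi(w)=\{p\}$ for an endpoint $w$ of $f$.
  Otherwise, let $p'$ be the last vertex before $p$ that is in the atom of an
  edge. The vertices between $p'$ and $p$, if any, all lie in one atom of a
  vertex or a triangle. By rule~\ref{r:edges}, $p$ and $p'$ are in two
  different ends at an endpoint $w$ of $f$. So $\pi(w)\subseteq N[\{p,p'\}]$,
  and the claim follows.

  Suppose now that two of the paths meet $\pi(x)$. They are anticomplete, so
  they meet the same end $\eta(xx',x)$. By the claim, each of them is the only
  path that meets $\pi(x')$, which is absurd. Hence for every edge $xy$, some
  $L_i$ avoids $\pi(x)\cup\pi(y)$. Its first vertex is then outside $A(xy)$, so
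  by~\eqref{eq:bd}, $L_i$ is anticomplete to $A(xy)$.
\end{proof}

\section{Structure of graphs with no tripod}\label{sec:tripod}

In this section $F$ is a theta-free graph, and $K_1,K_2,K_3$ are subsets of
$V(F)$ that may intersect. A \emph{tripod} is an induced tree $T$ of $F$
with the following two properties.
\begin{itemize}
\item $T$ is the union of three paths from a vertex $c$, its \emph{center}, to
  vertices $r_1,r_2,r_3$. The paths may have length~0, and any two of them
  share only $c$.
\item $T\cap K_i=\{r_i\}$ for $i=1,2,3$.
\end{itemize}
Let $F^*$ be obtained from $F$ by making each $K_i$ a clique and adding a new
vertex $z_i$ with neighborhood $K_i$. This graph need not be theta-free.

\begin{lemma}\label{l:star}
  One can find in polynomial time either a tripod, or a strip decomposition of
  $F^*$ in which $z_1,z_2,z_3$ are peripheral.
\end{lemma}

\begin{proof}
  Apply Theorem~\ref{th:tree} to $F^*$. If it returns a tree, take a minimal
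  subtree containing $z_1,z_2,z_3$. As $K_i\cup\{z_i\}$ is a clique, this tree
  has exactly one vertex in $K_i$, and $z_i$ is a leaf. So the tree is a
  subdivided claw that uses no added edge between vertices of $F$. Deleting its
  three leaves gives a tripod.
\end{proof}

The next lemma says that a particle can be cut off from one of the $z_i$ by
the two other sets $K_j$ and a set of bounded independence number.

\begin{lemma}\label{l:cell}
  Let $(H,\eta)$ be a strip decomposition of $F^*$ in which $z_1,z_2,z_3$ are
  peripheral, and let $e\in E(H)$. One can find in polynomial time an index
  $l$, sets $J_0\subseteq J\subseteq V(F)$ and a set $U$ with
  $A(e)\subseteq U\subseteq V(F^*)$, such that:
  \begin{enumerate}
  \item[(a)] $\alpha(J_0)\le8$ in $F$, and
    $J\setminus J_0\subseteq\bigcup_{j\ne l}K_j$;
  \item[(b)] every neighbor in $F^*$ of a vertex of $A(e)\cup(U\setminus J)$
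    is in $U\cup J$;
  \item[(c)] $z_l\notin U\cup J$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $x_i$ be a vertex of degree~1 in $H$ with $\pi(x_i)=\{z_i\}$, and let
  $e_i=x_iy_i$ be its edge. Say that $i$ \emph{owns} $x\in V(H)$ if
  $z_i\in\pi(x)$. So $i$ owns $x_i$, possibly $y_i$, and nothing else. No
  vertex $x$ has two owners $i$ and $j$. Indeed, $z_i$ and $z_j$ are
  non-adjacent, so they would be in the same end at $x$. Then
  $e_i=e_j=x_ix_j$, and $\pi(x)$ would be a single vertex.

  For each $x\in V(H)$ we choose an edge $\mu(x)$ at $x$, and we set
  $\sigma(x)=\pi(x)\setminus\eta(\mu(x))$. If $i$ owns $x$, we choose
  $\mu(x)=e_i$. Then $\sigma(x)\subseteq K_i$ by rule~\ref{r:join}.

  Suppose that $x$ has no owner, so that $\pi(x)\subseteq V(F)$. We claim that
  distinct ends at $x$ are complete to each other in $F$ itself. Otherwise some
  $K_i$ meets both $\eta(f,x)$ and $\eta(f',x)$, where $f\ne f'$. Say
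  $f\ne e_i$. As $z_i$ has a neighbor in $\eta(f)$, rule~\ref{r:edges} shows
  that $f$ is incident with $y_i$ and that $i$ owns $y_i$. So $x$ is neither
  $x_i$ nor $y_i$, whence $f=xy_i$ and $f'\ne e_i$. The same argument gives
  $f'=xy_i$, a contradiction. This proves the claim.

  If some end at $x$ contains three vertices that are pairwise non-adjacent in
  $F$, let $\mu(x)$ be its edge. Then $\sigma(x)$ is a clique of $F$, because
  $F$ has no induced $K_{2,3}$. Otherwise $\alpha(\pi(x))\le2$ in $F$, and we
  choose $\mu(x)$ arbitrarily. In both cases $\alpha(\sigma(x))\le2$ in $F$.

  Write $e=xy$, $\mu(x)=xx'$ and $\mu(y)=yy'$. Set
  \[
    J=\sigma(x)\cup\sigma(y)\cup\sigma(x')\cup\sigma(y'),
  \]
  and let $J_0$ be the union of those of these four sets whose vertex of $H$
  has no owner. At most one index owns a vertex of $\{x,x'\}\setminus\{y\}$.
  For if $i$ owns $x$, then $xx'=e_i$, so either $x'=x_i$, or $x=x_i$ and
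  $x'=y$. The same holds for $\{y,y'\}\setminus\{x\}$. Hence some index $l$
  owns none of $x,y,x',y'$, and (a) holds for it.

  Let $C_x=A(xx')$ if $\mu(x')=xx'$, and $C_x=\eta(xx')$ otherwise. Define
  $C_y$ in the same way, and set $U=A(e)\cup C_x\cup C_y$. Then
  $\pi(x)\cup\pi(y)\subseteq U\cup J$, so (b) holds for the vertices of $A(e)$
  by~\eqref{eq:bd}. If $\mu(x')=xx'$, then
  $N(C_x)\subseteq\sigma(x)\cup\sigma(x')\subseteq J$ by~\eqref{eq:bd}.
  Otherwise $\eta(xx',x')\subseteq J$, so every neighbor of a vertex of
  $C_x\setminus J$ is in $\eta(xx')\cup\pi(x)\cup\eta(x)\subseteq U\cup J$. The
  same applies to $C_y$, which proves (b). Finally, the only atoms of edges in
  $U$ are those of $xy$, $xx'$ and $yy'$. None of these edges is $e_l$, because
  $l$ owns $x_l$. This proves (c).
\end{proof}

\begin{lemma}\label{l:cut}
  Suppose that there is no tripod, and let $v\in V(F)$. Then there are an index
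  $l$ with $v\notin K_l$ and a set $J_0\subseteq V(F)$ with $\alpha(J_0)\le8$,
  such that every path of $F$ from $v$ to $K_l$ has a vertex other than $v$ in
  $J_0\cup\bigcup_{j\ne l}K_j$.
\end{lemma}

\begin{proof}
  Take the decomposition from Lemma~\ref{l:star}, and apply Lemma~\ref{l:cell}
  to an edge $e$ with $v\in A(e)$. By (b) and (c), $v\notin K_l$. Suppose that
  a path from $v$ to $K_l$ has no vertex of $J$ other than possibly $v$. By
  (b), its vertices after $v$ are all in $U\setminus J$. By (b) again,
  $z_l\in U\cup J$, contrary to (c).
\end{proof}

\section{Separating two vertices}\label{sec:pair}

In this section $G$ is a theta-free graph with $n$ vertices and clique number
$\omega$, and $s=(\omega+1)^8$. By Ramsey's theorem, every set $X$ with
$\alpha(X)\le8$ has at most $\binom{\omega+8}{8}\le s$ vertices. In
particular, two non-adjacent vertices have at most $s$ common neighbors.

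A \emph{bundle} from $u$ to $v$, where $u$ and $v$ are non-adjacent, is a set
$\mathcal P$ of paths from $u$ to $v$ with pairwise disjoint interiors. It is
\emph{closed} if there is a path $R$ from $u$ to $v$ whose interior is
anticomplete to the interiors of all paths of $\mathcal P$. It is \emph{long}
if all its paths have length at least~3. Any bundle becomes long after we
discard at most $s$ paths.

Let $\mathcal P$ be long and let $P\in\mathcal P$. The \emph{root} of $P$ is
the neighbor of $u$ in $P$. The \emph{tail} of $P$ is what remains after
deleting $u$ and the root. No root is adjacent to $v$, and $u$ has no neighbor
in a tail. For a set $Y$ of roots, let $d_P(Y)$ be the distance along $P$ from
$v$ to the nearest vertex of the tail with a neighbor in $Y$, or $\infty$ if
there is none. We say that $Y$ \emph{touches} $P$ if $d_P(Y)<\infty$. Each
root touches its own path.

\begin{lemma}\label{l:screen}
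  Let $\mathcal P$ be a long bundle. Suppose that $p=2$, or that $p=1$ and
  $\mathcal P$ is closed. Let $Y_1,\dots,Y_{p+1}$ be pairwise anticomplete sets
  of roots. Then there is an index $l\le p+1$ such that
  \[
    \min_{j\ne l}d_P(Y_j)\le d_P(Y_l)
  \]
  for all but at most $s$ paths $P\in\mathcal P$.
\end{lemma}

\begin{proof}
  Let $F$ be the subgraph induced by the union of the tails, and let
  $K_j=N(Y_j)\cap V(F)$ for $j\le p+1$. If $p=1$, let $K_3=\{v\}$.

  Suppose that there is a tripod, with center $c$. For $j\le p+1$, choose
  $y_j\in Y_j$ adjacent to $r_j$. Then $r_j$ is the only neighbor of $y_j$ in
  the tripod, so the $j$th path of the tripod extends through $y_j$ to $u$. If
  $p=1$, the third path ends at $v$, and we extend it to $u$ along the path $R$
  that closes $\mathcal P$. In both cases we obtain a theta with ends $c$ and
  $u$, a contradiction.

  So Lemma~\ref{l:cut} applies, and $l\le p+1$ since $v\notin K_l$. The tails
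  are disjoint except for $v$, so at most $s$ of them meet
  $J_0\setminus\{v\}$. All other paths of $\mathcal P$ satisfy the inequality.
\end{proof}

\begin{lemma}\label{l:rich}
  Let $0<\delta\le1/3$, and let $\mathcal P$ be a long bundle with
  $m\ge(s/\delta)^{15}$ paths. Suppose that $p=2$, or that $p=1$ and
  $\mathcal P$ is closed. Then there are four pairwise non-adjacent roots, each
  of which touches at least $(1-\delta)m/p$ paths.
\end{lemma}

\begin{proof}
  Call a root \emph{rich} if it touches at least $\theta m$ paths, where
  $\theta=(1-\delta)/p$. If the lemma fails, there are at most $s$ rich roots.

  We first bound the average degree $\bar d$ of the graph induced by the roots.
  By Tur\'an's theorem, the neighborhood of a vertex of degree $d$ contains at
  least $d^2/(2\omega)-d/2$ non-adjacent pairs. Each pair is counted at most
  $s$ times, so by convexity $\bar d^{\,2}/\omega-\bar d\le sm$. Hence
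  $\bar d\le\omega+\sqrt{\omega sm}$, and two independently and uniformly
  chosen roots are equal or adjacent with probability at most $3s/\sqrt m$.

  Let $k=\lceil(s/\delta)^3\rceil$, and note that $s/\delta\ge768$. Choose $k$
  paths of $\mathcal P$ independently and uniformly, and consider three events.
  \begin{itemize}
  \item Two of the chosen roots are equal or adjacent. This has probability at
    most $3sk^2/(2\sqrt m)<1/3$.
  \item Some chosen root is rich. This has probability at most $ks/m<1/3$.
  \item Some chosen root that is not rich touches more than
    $1+(\theta+\delta/4)k$ of the chosen paths. By Hoeffding's inequality, this
    has probability at most $k\exp(-\delta^2(k-1)/8)<1/3$.
  \end{itemize}
  Fix a choice for which none of them occurs. Then any $p$ chosen roots
  together touch at most $2+(1-\delta/2)k$ chosen paths.

  On the other hand, let $Y$ be the set of chosen roots. It is independent and
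  touches all $k$ chosen paths. While $|Y|>p$, split $Y$ into $p+1$ parts whose
  sizes differ by at most one, and delete the part $Y_l$ given by
  Lemma~\ref{l:screen}. Each step deletes at least a sixth of $Y$, and the
  number of chosen paths touched by $Y$ drops by at most $s$. There are at most
  $6\ln k$ steps. So we reach at most $p$ roots that together touch at least
  $k-6s\ln k$ chosen paths. This is a contradiction, since
  $\delta k/2>2+6s\ln k$.
\end{proof}

From now on, let $L=\lfloor\log n\rfloor+1$, $\delta=1/(6L)$ and
$M=(s/\delta)^{15}$. The \emph{excess} of a bundle is the sum of $\ell-2$ over
the lengths $\ell$ of its paths. It is a non-negative integer, and it is at
most $n$.

\begin{lemma}\label{l:closed}
  Every closed bundle has fewer than $4M$ paths.
\end{lemma}

\begin{proof}
  Let $\mathcal P$ be a closed bundle from $u$ to $v$ with $m\ge2M$ paths,
  closed by $R$. We show that there is a closed bundle with at least
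  $(1-3\delta)m$ paths and at most half the excess of $\mathcal P$.

  Discard at most $s$ paths to make $\mathcal P$ long. By Lemma~\ref{l:rich}
  with $p=1$, there are non-adjacent roots $y$ and $y'$ such that at least
  $(1-2\delta)(m-s)$ paths are touched by both. By Lemma~\ref{l:screen}, after
  possibly exchanging $y$ and $y'$, at least
  $(1-2\delta)(m-s)-s\ge(1-3\delta)m$ paths $P$ satisfy
  \[
    1\le d_P(y)\le d_P(y')<\infty.
  \]

  Let $P$ be such a path, of length $\ell$, and set $d=d_P(y)$ and
  $d'=d_P(y')$. Then $d'\le\ell-2$. The first $d$ edges of the tail, starting
  from $v$, give a path from $v$ to $y$ of length $d+1$. For a second path,
  start at $y'$, go to the vertex of the tail at distance $d'$ from $v$, follow
  the tail towards $v$ until the first neighbor of $y$, and end at $y$. This
  path has length at most $d'-d+2$. So the two paths have total excess at most
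  $d'-1\le\ell-2$.

  The paths of the first kind form a bundle from $y$ to $v$, which is closed by
  the edge $yu$ followed by $R$. The paths of the second kind form a bundle
  from $y'$ to $y$, which is closed by the path $y'uy$. One of these two
  bundles has at most half the excess of $\mathcal P$, as required.

  If some closed bundle has at least $4M$ paths, we can apply this step $L$
  times, because $(1-3\delta)^L\ge1/2$. We obtain a bundle with at least $2M$
  paths and excess at most $n/2^L<1$. All its paths have length~2, so its ends
  have more than $s$ common neighbors, a contradiction.
\end{proof}

The following answers Question~\ref{q:pair}.

\begin{theorem}\label{th:pair}
  There are constants $c$ and $d$ such that in every $n$-vertex theta-free
  graph $G$, any two non-adjacent vertices are separated by a set of size at
  most $(\omega(G)\log n)^c$, and by a set $X$ with $\alpha(X)\le\log^dn$.
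\end{theorem}

\begin{proof}
  Suppose that a long bundle from $u$ to $v$ has $m\ge72M$ paths. By
  Lemma~\ref{l:rich} with $p=2$, there are four pairwise non-adjacent roots
  that each touch at least $m/3$ paths. By inclusion--exclusion, there are two
  of them, $y$ and $y'$, such that at least $m/18\ge4M$ paths are touched by
  both. The tail of each of these paths contains the interior of a path from
  $y$ to $y'$ that avoids $v$. We obtain a bundle closed by $yuy'$, contrary to
  Lemma~\ref{l:closed}.

  So every bundle has fewer than $72M+s$ paths. By Menger's theorem, $u$ and
  $v$ are separated by a set of size less than $72M+s$, which is polynomial in
  $\omega$ and $\log n$. If they are in different components, the empty set
  will do. Otherwise $\omega\log n>3$, so the constants can be absorbed into
  the exponent $c$. The second statement follows from Theorem~\ref{th:cel}.
\end{proof}

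\section{Balanced decompositions of theta-free graphs}\label{sec:bal}

In this section $G$ is a theta-free graph with $n\ge2$ vertices. A set is
\emph{small} if it contains at most $n/2$ vertices of $G$. A strip
decomposition is \emph{balanced} if all its particles are small. A set
$S\subseteq V(G)$ is \emph{good} if $G\setminus N[S]$ has a balanced strip
decomposition. When an algorithm is given or returns a good set, the
decomposition comes with it. Supersets of good sets are good, and the path of
Lemma~\ref{l:gy} is good. Our aim is to find a good set with few vertices.

\begin{lemma}\label{l:swap}
  Let $S$ be good, let $B\subseteq V(G)$ and let $S^*\supseteq S\setminus B$.
  If every component of $G\setminus N[S^*]$ is small or anticomplete to $B$,
  then $S^*$ is good.
\end{lemma}

\begin{proof}
  A component that is anticomplete to $B$ is an induced subgraph of
  $G\setminus N[S]$, so it inherits a balanced decomposition. A small component
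  can be taken as a single particle.
\end{proof}

\begin{lemma}\label{l:drop}
  Let $Q_1,\dots,Q_4$ be pairwise anticomplete, possibly empty, paths, and
  suppose that $W\cup Q_1\cup\dots\cup Q_4$ is good. Then one can find in
  polynomial time an index $i$ and a set $W'$ of $O(\log n)$ vertices such that
  $W\cup W'\cup\bigcup_{j\ne i}Q_j$ is good.
\end{lemma}

\begin{proof}
  We maintain a set $W'$ and sets $S_l\subseteq Q_l$, for $l=1,2,3$, such that
  \[
    S=W\cup W'\cup S_1\cup S_2\cup S_3\cup Q_4
  \]
  is good. At the start, $W'=\emptyset$ and $S_l=Q_l$. We describe a step that
  adds a bounded number of vertices to $W'$, and either finishes the proof or
  deletes at least a tenth of some $S_l$. There are then $O(\log n)$ steps.

  If some $S_l$ has at most four vertices, we add them to $W'$ and finish with
  $i=l$. Otherwise, we cut each $Q_l$, for $l=1,2,3$, into five consecutive
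  subpaths, called \emph{blocks}, each containing at least a tenth of $S_l$.
  Let $D_l$ be the set of vertices outside $Q_l$ that have a neighbor in each
  block of $Q_l$. This set is a clique: two non-adjacent vertices of $D_l$
  would be the ends of a theta through the first, third and fifth blocks. Set
  \[
    F=G\setminus\bigcup_{l\le3}(Q_l\cup D_l)
    \quad\text{and}\quad K_l=N(Q_l)\cap V(F),
  \]
  and apply Lemma~\ref{l:star}.

  \medskip
  \noindent\emph{Case 1: we obtain a strip decomposition of $F^*$.}
  The graphs $F^*$ and $G$ agree on
  $V(G)\setminus N[Q_1\cup Q_2\cup Q_3]$. So if all particles are small, then
  $Q_1\cup Q_2\cup Q_3$ is good and we finish with $i=4$.

  Otherwise, apply Lemma~\ref{l:cell} to an edge $e$ such that $A(e)$ is not
  small, and let $l$, $J_0$, $J$, $U$ be its output. Add to $W'$ a maximal
  independent subset of $J_0$ and one vertex of each non-empty $D_j$. Set
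  $S^*=W\cup W'\cup\bigcup_{j\ne l}Q_j$, where $j$ ranges over $\{1,2,3,4\}$.
  Then $N[S^*]$ contains $J$ and $D_1\cup D_2\cup D_3$.

  Let $C$ be a component of $G\setminus N[S^*]$ that is not small. It meets
  $A(e)$, so it has a vertex in $U\setminus J$. By (b) and (c) of
  Lemma~\ref{l:cell}, no vertex of $U\setminus J$ is in $K_l$. Hence a vertex
  of $C\cap U$ has no neighbor in $Q_l$. Its neighbors in $C$ are therefore in
  $F$, and by (b) they are in $U$. It follows that $C\subseteq U\setminus J$
  and that $C$ is anticomplete to $Q_l$. By Lemma~\ref{l:swap}, $S^*$ is good,
  and we finish with $i=l$.

  \medskip
  \noindent\emph{Case 2: we obtain a tripod.}
  Let $c$ be its center. The vertex $r_l$ has a neighbor in $Q_l$ and is not in
  $D_l$, so some block $B_l$ contains no neighbor of $r_l$. Extend the $l$th
  path of the tripod from $r_l$ to a neighbor in $Q_l$ that is nearest to
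  $B_l$, and then along $Q_l$ through all of $B_l$. Since $r_l$ is the only
  vertex of the tripod with a neighbor in $Q_l$, we obtain an induced
  subdivided claw with center $c$. Deleting $c$ leaves three pairwise
  anticomplete paths $L_1,L_2,L_3$ with $B_l\subseteq L_l$. Let $x_l$ be the
  neighbor of $c$ in $L_l$, let $W_0=\{c,x_1,x_2,x_3\}$, and let $F'$ be the
  subgraph of $G$ induced by
  \[
    (V(G)\setminus N[W_0])\cup L_1\cup L_2\cup L_3.
  \]

  Each $x_l$ has degree at most~1 in $F'$, and these three vertices are the
  only neighbors of $c$ in $F'$. A minimal induced tree of $F'$ containing
  $x_1,x_2,x_3$ would thus form a theta with $c$. So Lemma~\ref{l:tidy} gives a
  strip decomposition of $F'$ in which $x_1,x_2,x_3$ are peripheral. If it is
  balanced, then $W_0$ is good. We add $W_0$ to $W'$ and finish with any $i$.

  Otherwise, let $A$ be a particle that is not small. By Lemma~\ref{l:tidy},
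  there is a set $W_1$ of at most two vertices such that $N[W_1]$ contains the
  neighborhood of $A$ in $F'$. By Lemma~\ref{l:legs}, $A$ is anticomplete to
  some $L_l$, and hence to $B_l$. Every component of
  $G\setminus N[W_0\cup W_1]$ is either contained in $A$, or disjoint from $A$
  and therefore small. By Lemma~\ref{l:swap},
  $(S\setminus B_l)\cup W_0\cup W_1$ is good. We add $W_0\cup W_1$ to $W'$,
  replace $S_l$ by $S_l\setminus B_l$, and go to the next step.
\end{proof}

\begin{lemma}\label{l:good}
  One can find in polynomial time a good set of $O(\log^2n)$ vertices.
\end{lemma}

\begin{proof}
  We maintain a set $W$ and three pairwise anticomplete paths whose union with
  $W$ is good. We start with $W=\emptyset$, the path of Lemma~\ref{l:gy} and
  two empty paths. In each round, we move a middle vertex of the longest path
  to $W$. This splits that path into two paths, each with at most half as many
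  vertices. We then apply Lemma~\ref{l:drop} to return from four paths to
  three. Every three rounds, the largest number of vertices in a path is at
  least halved. So after $O(\log n)$ rounds all three paths are empty, and $W$
  is a good set of $O(\log^2n)$ vertices.
\end{proof}

\section{Applications to independent sets}\label{sec:app}

The set $N[W]$ deleted in Section~\ref{sec:bal} may have a large independence
number. We now use Theorem~\ref{th:pair} to replace it by a set on which an
algorithm can branch.

\begin{lemma}\label{l:thin}
  Given a theta-free graph $G$, a set $U\subseteq V(G)$ and an integer
  $t\ge1$, one can find in polynomial time a set $Z$ with $\alpha(Z)\le6t^2$
  such that $|N[y]\cap(U\setminus Z)|\le|U|/t$ for every vertex $y\notin Z$.
\end{lemma}

\begin{proof}
  We may assume that $U\ne\emptyset$. Start with $Z_0=\emptyset$. As long as
  two non-adjacent vertices have at least $|U|/(2t^2)$ common neighbors in
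  $U\setminus Z_0$, add these common neighbors to $Z_0$. This happens at most
  $2t^2$ times, so $\alpha(Z_0)\le4t^2$. Let $Z_1$ be the set of vertices $y$
  with $|N[y]\cap(U\setminus Z_0)|>|U|/t$. If $Z_1$ had $2t$ pairwise
  non-adjacent vertices, inclusion--exclusion would give
  \[
    |U|>2|U|-\binom{2t}{2}\frac{|U|}{2t^2}>|U|.
  \]
  So $\alpha(Z_1)<2t$, and we take $Z=Z_0\cup Z_1$.
\end{proof}

\begin{lemma}\label{l:find}
  Given non-adjacent vertices $u$ and $v$ of an $n$-vertex theta-free graph,
  one can find in quasi-polynomial time a set with independence number
  $(\log n)^{O(1)}$ that separates them.
\end{lemma}

\begin{proof}
  By Theorem~\ref{th:pair}, some set $X$ with
  $\alpha(X)\le b=\lceil\log^dn\rceil$ separates $u$ from $v$. Let
  $U_0=V(G)$. Given $U_{j-1}$, let $Z_j$ be the set returned by
  Lemma~\ref{l:thin} for $U_{j-1}$ and $t=2b$. Let $I_j$ be a maximal
  independent subset of $X\cap(U_{j-1}\setminus Z_j)$, and set
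  $U_j=N[I_j]\cap(U_{j-1}\setminus Z_j)$. Then $|U_j|\le|U_{j-1}|/2$ and
  $X\subseteq Z_1\cup\dots\cup Z_j\cup U_j$.

  For $r=\lfloor\log n\rfloor+1$ we have $U_r=\emptyset$. So
  $(Z_1\cup\dots\cup Z_r)\setminus\{u,v\}$ separates $u$ from $v$, and its
  independence number is at most $24b^2r$. The algorithm does not know $X$, but
  it can try all sequences $I_1,\dots,I_r$ of sets of size at most $b$, and
  test each resulting set. There are at most $(n+1)^{br}$ such sequences.
\end{proof}

Here is our structure theorem.

\begin{theorem}\label{th:structure}
  Every theta-free graph $G$ with $n\ge3$ vertices has a set $X$ with
  $\alpha(X)\le(\log n)^{O(1)}$ such that $G\setminus X$ has a strip
  decomposition in which every particle has at most $n/2$ vertices. The set and
  the decomposition can be found in quasi-polynomial time.
\end{theorem}

\begin{proof}
  Let $k=O(\log^2n)$ be a positive integer that bounds the size of the set
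  given by Lemma~\ref{l:good} for all graphs with at most $n$ vertices. (In a
  graph with at most one vertex, the whole vertex set is good.) Let
  $r=\lfloor\log n\rfloor+2$, $G_0=G$ and $U_0=V(G)$. For $j=1,\dots,r$, do the
  following.
  \begin{itemize}
  \item Apply Lemma~\ref{l:thin} to $G_{j-1}$ and $U_{j-1}$ with $t=2k$, and
    call its output $Z_j$.
  \item Apply Lemma~\ref{l:good} to $G_{j-1}\setminus Z_j$, and call its output
    $W_j$.
  \item Set $G_j=G_{j-1}\setminus(Z_j\cup W_j)$ and
    $U_j=U_{j-1}\cap V(G_j)\cap N[W_j]$.
  \end{itemize}
  Then $|U_j|\le|U_{j-1}|/2$, so $U_{r-1}=\emptyset$. Let
  $W=W_1\cup\dots\cup W_r$. For each pair of non-adjacent vertices of $W$, find
  a set that separates them in $G$ by Lemma~\ref{l:find}. Let $X$ be the union
  of these sets with $W$ and $Z_1,\dots,Z_r$. Then
  $\alpha(X)\le(\log n)^{O(1)}$.

  It is enough to decompose each component $C$ of $G\setminus X$. No path with
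  interior in $C$ joins two non-adjacent vertices of $W$, so the vertices of
  $W$ with a neighbor in $C$ form a clique. Suppose that this clique contains a
  vertex $w_j\in W_j$ for every $j$. Then for all $j<r$, the vertex $w_r$ is in
  $G_j$ and is adjacent to $w_j$. So $w_r\in U_{r-1}$, a contradiction.

  Hence $C$ is anticomplete to some $W_j$. It is then an induced subgraph of
  $(G_{j-1}\setminus Z_j)\setminus N[W_j]$, and it inherits a strip
  decomposition whose particles have at most $n/2$ vertices.
\end{proof}

The following answers Question~\ref{q:main}.

\begin{theorem}\label{th:algo}
  The Max Weight Independent Set problem can be solved in quasi-polynomial time
  in theta-free graphs.
\end{theorem}

\begin{proof}
  We solve graphs with at most two vertices directly. Otherwise, we find $X$
  and the decomposition of Theorem~\ref{th:structure}. There are
  quasi-polynomially many independent sets $I\subseteq X$, and we list them by
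  increasing size. For each $I$, we restrict the decomposition to
  $G\setminus(X\cup N(I))$ and solve MWIS in this graph by
  Theorem~\ref{th:match}, answering the oracle calls recursively. We add $I$ to
  the solution, and return the heaviest set obtained in this way. It is
  optimal, because the intersection of an optimal solution with $X$ is among
  the sets $I$.

  Each recursive call is on a theta-free graph with at most $n/2$ vertices. So
  the recursion has depth $O(\log n)$, and each call makes quasi-polynomially
  many further calls.
\end{proof}

This decides, for each way of excluding Truemper configurations by kind, on
which side MWIS falls. For the statement, recall that a \emph{wheel} is an
induced cycle of length at least~4 together with a vertex that has at least
three neighbors in it, and that prisms and pyramids contain triangles.

\begin{theorem}
  Let $\mathcal C$ be the class obtained by excluding, as induced subgraphs,
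  some of the four kinds of graphs: thetas, prisms, pyramids and wheels. If
  thetas are excluded, then MWIS is solvable in quasi-polynomial time in
  $\mathcal C$. Otherwise it is NP-hard in $\mathcal C$.
\end{theorem}

\begin{proof}
  The first statement is Theorem~\ref{th:algo}. The second is the classical
  observation of Poljak~\cite{Poljak}. Subdividing every edge of a graph twice
  increases its independence number by the number of its edges. The new graph
  has no triangle and no two adjacent vertices of degree at least~3, so it
  contains no prism, pyramid or wheel.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACHS} T.~Abrishami, M.~Chudnovsky, S.~Hajebi and S.~Spirkl. Induced
  subgraphs and tree decompositions III. Three-path-configurations and
  logarithmic treewidth. \emph{Advances in Combinatorics}, 2022.

\bibitem{BC} \'E.~Bonnet and Y.~Chang. QPTAS for Max Weight Independent Set in
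  graphs with strongly edge-sublinear separators. arXiv:2610.16025, 2026.

\bibitem{CCLMS} M.~Chudnovsky, J.~Codsi, D.~Lokshtanov, M.~Milani\v c and
  V.~Sivashankar. Tree independence number V. Walls and claws. Preprint, 2025.

\bibitem{CEL} M.~Chudnovsky, A.~E~S and D.~Lokshtanov. (Treewidth,
  clique)-boundedness and poly-logarithmic tree-independence.
  arXiv:2510.15074, 2025.

\bibitem{CGHLS} M.~Chudnovsky, P.~Gartland, S.~Hajebi, D.~Lokshtanov and
  S.~Spirkl. Tree independence number IV. Even-hole-free graphs. In
  \emph{Proceedings of SODA}, 2025.

\bibitem{CHLS} M.~Chudnovsky, S.~Hajebi, D.~Lokshtanov and S.~Spirkl. Tree
  independence number II. Three-path-configurations. Preprint, 2024.

\bibitem{CPPT} M.~Chudnovsky, M.~Pilipczuk, M.~Pilipczuk and S.~Thomass\'e.
  Quasi-polynomial time approximation schemes for the Maximum Weight
  Independent Set problem in $H$-free graphs. \emph{SIAM Journal on Computing},
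  53:47--86, 2024.

\bibitem{CS} M.~Chudnovsky and P.~Seymour. The three-in-a-tree problem.
  \emph{Combinatorica}, 30:387--417, 2010.

\bibitem{CT} M.~Chudnovsky and N.~Trotignon. On treewidth and maximum cliques.
  arXiv:2405.07471, 2024.

\bibitem{CMPRR} J.~Czy\.zewska, T.~Masa\v r\'ik, M.~Pilipczuk, A.~Reinald and
  P.~Rz\k{a}\.zewski. Induced Erd\H{o}s--P\'osa property for long holes, long
  thetas, and beyond. arXiv:2607.07697, 2026.

\bibitem{DMS} C.~Dallard, M.~Milani\v c and K.~\v Storgel. Treewidth versus
  clique number. III. Tree-independence number of graphs with a forbidden
  structure. \emph{Journal of Combinatorial Theory, Series B}, 167:338--391,
  2024.

\bibitem{GLMPPR} P.~Gartland, D.~Lokshtanov, T.~Masa\v r\'ik, M.~Pilipczuk,
  M.~Pilipczuk and P.~Rz\k{a}\.zewski. Maximum Weight Independent Set in graphs
  with no long claws in quasi-polynomial time. In \emph{Proceedings of STOC},
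  2024.

\bibitem{MMNOPRS} K.~Majewski, T.~Masa\v r\'ik, J.~Masa\v r\'ikov\'a,
  K.~Okrasa, M.~Pilipczuk, P.~Rz\k{a}\.zewski and M.~Soko\l owski. Max Weight
  Independent Set in graphs with no long claws: an analog of the Gy\'arf\'as'
  path argument. \emph{ACM Transactions on Computation Theory}, 16, 2024.

\bibitem{Minty} G.~J.~Minty. On maximal independent sets of vertices in
  claw-free graphs. \emph{Journal of Combinatorial Theory, Series B},
  28:284--304, 1980.

\bibitem{NT} D.~Nakamura and A.~Tamura. A revision of Minty's algorithm for
  finding a maximum weight stable set of a claw-free graph. \emph{Journal of
    the Operations Research Society of Japan}, 44:194--204, 2001.

\bibitem{Poljak} S.~Poljak. A note on stable sets and colorings of graphs.
  \emph{Commentationes Mathematicae Universitatis Carolinae}, 15:307--309,
  1974.

\bibitem{RTV} M.~Radovanovi\'c, N.~Trotignon and K.~Vu\v skovi\'c. The (theta,
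  wheel)-free graphs. Part III: Cliques, stable sets and coloring.
  \emph{Journal of Combinatorial Theory, Series B}, 143:185--218, 2020.

\bibitem{ST} N.~L.~D.~Sintiari and N.~Trotignon. (Theta, triangle)-free and
  (even hole, $K_4$)-free graphs. Part 1: Layered wheels. \emph{Journal of
    Graph Theory}, 97:475--509, 2021.

\end{thebibliography}

\end{document}
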